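\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage[a4paper,left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Db}{\mathrm{D^{b}_{coh}}}
\newcommand{\An}{\mathrm{An}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
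\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\begin{document}

\title[The K\"unneth standard conjecture for K\"ahler surfaces]{Failure of the K\"unneth standard conjecture for K\"ahler surfaces via direct images}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that Grothendieck's K\"unneth standard conjecture fails for compact K\"ahler surfaces, even when algebraic cycles are replaced by Chern classes of arbitrary coherent sheaves.
More precisely, let $X$ be a compact K\"ahler surface with $b_1(X)>0$ such that $H^2(X,\Q)$ has no subquotient with $h^{2,0}=1$.
Then the K\"unneth components of the diagonal are combinations of such Chern classes if and only if $X$ is projective.
We also disprove the K\"ahler sign conjecture, and we give a simply connected counterexample in dimension three.
The proof combines Grauert's direct image theorem and the Riemann--Roch--Grothendieck formula with an isotropy property of the support of a Fourier--Mukai transform.
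\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper shows that coherent sheaves on the square of a compact K\"ahler manifold need not be able to separate the degrees of its cohomology.

Let $V$ be a connected compact K\"ahler manifold of dimension $n$.
A class in $H^{\bullet}(V,\Q)$ is called \emph{analytic} if it is a rational polynomial in the Chern classes of coherent $\cO_V$-modules.
If $V$ is projective, the analytic classes are the algebraic ones.
The class of the diagonal of $V\times V$ splits as
\begin{align}\label{eq:kun}
&[\Delta_V]=\sum_{i=0}^{2n}\pi_i,&\pi_i\in H^{2n-i}(V,\Q)\otimes H^{i}(V,\Q).
\end{align}
Each $\pi_i$ is a Hodge class, and it acts on $H^\bullet(V,\Q)$ as the projection onto $H^i(V,\Q)$.
We say that \emph{the K\"unneth conjecture holds for $V$} if all the $\pi_i$ are analytic.
For projective $V$, this is one of Grothendieck's standard conjectures \cite{Gro69}.
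It is a classical theorem for projective surfaces \cite{Kle68,Mur90}.

\begin{thm}\label{thm:A}
Let $X$ be a compact K\"ahler surface with $b_1(X)>0$.
Assume that the Hodge structure $H^2(X,\Q)$ has no subquotient with $h^{2,0}=1$.
Then the K\"unneth conjecture holds for $X$ if and only if $X$ is projective.
\end{thm}

If $b_1(X)=0$, the conjecture is trivially true.
It is also true for all complex tori, so that some assumption on $H^2(X,\Q)$ is necessary.
Non-projective surfaces satisfying the assumptions of Theorem \ref{thm:A} are easy to write down: most principal elliptic bundles over a curve of genus at least two will do (Proposition \ref{prop:ex}).

\begin{thm}\label{thm:B}
The following statements hold.
\begin{enumerate}[\indent a)]
\item There is a compact K\"ahler surface for which a rational combination $\sum_i a_i\pi_i$ is analytic if and only if $a_1=a_2=a_3$.
In particular, the projector $\pi_0+\pi_2+\pi_4$ onto the even cohomology is not analytic.
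\item There is a simply connected compact K\"ahler threefold for which the K\"unneth conjecture fails.
\end{enumerate}
Both examples can be chosen to be arbitrarily small deformations of projective manifolds for which the K\"unneth conjecture holds.
\end{thm}

The dimensions in Theorem \ref{thm:B} are the smallest possible, and products with projective spaces give examples in all the higher dimensions.
The algebraicity of the even projector is known as the sign conjecture.
It is what one uses to modify the commutativity constraint when constructing a Tannakian category of motives (cf.\ \cite{Jan92}).
By a), motives built from K\"ahler manifolds and analytic correspondences have no weight grading, not even modulo two.

\subsection{Coherent sheaves and Hodge classes}
Grauert's theorem \cite{Gra60} asserts that proper direct images preserve coherence.
Shen--Yu \cite{SY25} recently proved it again by means of the antiholomorphic superconnections of Block \cite{Blo10} and Bismut--Shen--Wei \cite{BSW23}.
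Together with the Riemann--Roch--Grothendieck formula \cite{OTT85,Lev87,BSW23}, it implies that analytic classes are stable under push-forward.
They therefore form a theory of correspondences, which contains the classes of all analytic subsets and the Chern classes of all holomorphic vector bundles.
The basic question is how large this theory is.

Zucker \cite{Zuc77} observed that analytic subsets do not generate the Hodge classes of a K\"ahler manifold.
Voisin \cite{Voi02} proved that coherent sheaves do not generate them either.
Her result is the closest precedent of the present one.
It concerns Weil classes on a four-dimensional torus, and it relies on Hermitian--Yang--Mills connections.
It does not bear on the standard conjectures, since the K\"unneth conjecture holds for every torus.
In contrast, the classes $\pi_i$ exist on every K\"ahler manifold, they remain Hodge classes under every K\"ahler deformation, and in our examples their projective counterparts are algebraic for elementary reasons.

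\subsection{A Hodge structure attached to an elliptic surface}
A non-projective surface as in Theorem \ref{thm:A} is an elliptic fibration $f:X\to C$ over a curve of positive genus.
Let $J\to C$ be its Jacobian, which is a projective surface.
The $(0,2)$-component of a rational class of degree one on the fibres of $f$ defines an element $\alpha\in H^{0,2}(J)$.
It plays the role of Kodaira's twisting class \cite{Kod63}.
We consider the smallest Hodge substructure $T\subset H^2(J,\Q)$ modulo which $\alpha$ comes from a rational class.
If $X$ is not projective, then $T\neq0$.
Our main result, Theorem \ref{thm:main}, shows that $\pi_1$ is not analytic as soon as $\dim T^{2,0}\ge2$.

\subsection{Direct images and isotropic subvarieties}
A coherent sheaf on $X\times X$ has a fibrewise Fourier--Mukai transform \cite{Muk81}.
This transform is only defined locally on $J\times J$, but its support is a well-defined algebraic subset.
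We prove that this support is isotropic for all the forms $\mathrm{pr}_1^*s+\mathrm{pr}_2^*s$, $s\in T^{2,0}$ (Theorem \ref{thm:iso}).

Up to products of curves, which play no role, an isotropic surface in $J\times J$ is a multivalued map which preserves the forms in $T^{2,0}$ up to sign.
If there are two independent such forms, it preserves the elliptic fibration, and its two degrees along the fibres are equal.
By Riemann--Roch--Grothendieck, this equality of degrees becomes a linear relation between the actions of an analytic correspondence on $H^1(X)$ and on $H^3(X)$.
The projector $\pi_1$ violates this relation.

The relation between sheaves on a genus one fibration and twisted sheaves on its Jacobian is due to C\u{a}ld\u{a}raru \cite{Cal00}, Donagi--Pantev \cite{DP08} and Ben-Bassat \cite{BB09}.
Brînz\u{a}nescu--Moraru \cite{BM06} and Brînz\u{a}nescu--Halanay--Trautmann \cite{BHT13} used it to study bundles on non-K\"ahler elliptic fibrations.
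In that language, Theorem \ref{thm:iso} rests on the familiar fact that a gerbe which carries a twisted sheaf of positive rank is torsion.
Holomorphic $2$-forms are used to constrain correspondences in the spirit of Mumford \cite{Mum69}.

\subsection{Some remarks}
We do not use gerbes or derived equivalences.
We replace $J$ by the fibre product $X\times_CX$, on which the transform becomes an ordinary direct image.
No assumption is made on the singular or multiple fibres of $f$.

Besides Hodge theory, the proof of Theorem \ref{thm:A} uses Grauert's theorem, the Riemann--Roch--Grothendieck formula, Hironaka's desingularization \cite{Hir64}, and the basic theory of elliptic surfaces \cite{Kod63,BHPV04}.

One case is not settled here, namely that of the elliptic surfaces with $b_1>0$ and $\dim T^{2,0}=1$.
It includes the non-projective elliptic tori, for which the conjecture is true.

\subsection{Organisation of the paper}
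Section \ref{S:statement} introduces analytic classes and the Hodge structure $T$, and states the main result.

In Section \ref{S:direct}, we construct the transform of a coherent sheaf on $X\times X$, and we study its support.

In Section \ref{S:proof}, we prove the main result, and we deduce Theorem \ref{thm:A}.

Section \ref{S:examples} contains the examples and the proof of Theorem \ref{thm:B}.

Manifolds are connected, and Hodge structures are rational.
The symbol $\boxtimes$ denotes external products of sheaves or of cohomology classes.
Resolutions are obtained by blowing up, and are isomorphisms over the regular locus.
Thus an irreducible analytic subset of a compact K\"ahler (resp.\ projective) manifold has a K\"ahler (resp.\ projective) resolution.

\section{Statement of the main result}\label{S:statement}
In this section, we fix the notation and we state the theorem from which all the others follow.

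In Section \ref{s:ch}, we recall the properties of the Chern character of coherent sheaves.

In Section \ref{s:rat}, we attach a Hodge substructure to a class of type $(0,2)$.

In Section \ref{s:ell}, we apply this construction to elliptic surfaces, and we state the main result.

\subsection{Analytic classes}\label{s:ch}
Let $V$ be a compact complex manifold.
By \cite{Blo10} and \cite[Theorem 6.5.1]{BSW23}, every object $\cF$ of $\Db(V)$ is represented by an antiholomorphic superconnection.
Its diagonal $(D,v_0)$ is a bounded complex of smooth vector bundles.
Put
\begin{align}
\ch(\cF)=\sum_i(-1)^i\ch(D^i)\in H^{\rm even}(V,\Q).
\end{align}
This is the de Rham image of the Chern character of \cite[Chapter 8]{BSW23}.
It is additive in distinguished triangles, and it commutes with derived tensor products and derived inverse images.
By \cite[Theorem 5.2.1]{BSW23}, the complex $(D,v_0)$ is exact outside the support ${\rm Supp}\,\cF$ of the cohomology of $\cF$.
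Therefore,
\begin{align}\label{eq:supp}
\ch(\cF)_{|V\setminus{\rm Supp}\,\cF}=0.
\end{align}

Let $\varphi:V\to V'$ be a holomorphic map of compact complex manifolds.
By Grauert's theorem, $R\varphi_*$ sends $\Db(V)$ to $\Db(V')$.
The Riemann--Roch--Grothendieck formula \cite{Lev87,BSW23} reads
\begin{align}\label{eq:rrg}
\Td(TV')\,\ch(R\varphi_*\cF)=\varphi_*\left[\Td(TV)\,\ch(\cF)\right].
\end{align}

Let $\An(V)\subset H^{\rm even}(V,\Q)$ be the vector space spanned by the total Chern characters of the coherent sheaves on $V$.
The next result is well known (cf.\ \cite[Section 1]{Voi02}).

\begin{prop}\label{prop:an}
The space $\An(V)$ is the graded algebra of analytic classes.
It is stable under $\varphi^*$ and $\varphi_*$, and it contains the classes of the analytic subsets of $V$.
\end{prop}
\begin{proof}
By the above, $\An(V)$ is an algebra, and it is stable under inverse images.
The graded symmetric and exterior squares of an antiholomorphic superconnection are again antiholomorphic superconnections.
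The difference of their Chern characters is $\sum_k2^k\ch_k(\cF)$.
So $\An(V)$ is stable under the operator which acts by $2^k$ on $H^{2k}(V,\Q)$, and is therefore graded.
It is thus the algebra generated by the $\ch_k(\cF)$, or equivalently by the Chern classes.
Since the Todd classes are invertible in this algebra, \eqref{eq:rrg} gives the stability under $\varphi_*$.
The class of an irreducible analytic subset is the push-forward of $1$ from a resolution.
\end{proof}

In particular, the composition of two analytic correspondences is analytic.

Now let $X$ be a compact K\"ahler surface.
If $a\in H^\bullet(X,\C)$, we denote by $a^{(i)}$ its component of degree $i$.
By \eqref{eq:kun},
\begin{align}\label{eq:pair}
\int_{X\times X}\pi_i\,(a\boxtimes a')=\int_Xa^{(i)}a'^{(4-i)}.
\end{align}
The classes $\pi_0,\pi_4$ are those of $\{{\rm pt}\}\times X$ and $X\times\{{\rm pt}\}$.
Hence $\pi_0$, $\pi_4$ and $\pi_1+\pi_2+\pi_3$ are always analytic.

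\subsection{Rational classes of type $(0,2)$}\label{s:rat}
Let $H$ be a polarizable Hodge structure of weight $2$.
We call $\alpha\in H^{0,2}$ \emph{rational} if it is the $(0,2)$-component of an element of the $\Q$-vector space $H$.

\begin{prop}\label{prop:T}
If $\alpha\in H^{0,2}$, there is a smallest Hodge substructure $T(\alpha)\subset H$ such that the image of $\alpha$ in $H/T(\alpha)$ is rational.
If $\varphi:H\to H'$ is a morphism of polarizable Hodge structures, then
\begin{align}\label{eq:funct}
T(\varphi\alpha)=\varphi\left(T(\alpha)\right).
\end{align}
Moreover, $T(\alpha)^{2,0}=0$ if and only if $T(\alpha)=0$, that is, if and only if $\alpha$ is rational.
\end{prop}
\begin{proof}
Morphisms preserve rationality.
Polarizable Hodge structures are semisimple, so an injective morphism has a left inverse.
Hence a class is rational if and only if its image under an injective morphism is rational.

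Since $H/(H_1\cap H_2)$ embeds in $H/H_1\oplus H/H_2$, the substructures modulo which $\alpha$ is rational are stable under intersection.
So there is a smallest one $T(\alpha)$, and $\alpha$ is rational modulo $H_1$ if and only if $T(\alpha)\subset H_1$.

If $H_1'\subset H'$ is a substructure, then $H/\varphi^{-1}(H_1')$ embeds in $H'/H_1'$.
Thus $\varphi\alpha$ is rational modulo $H_1'$ if and only if $T(\alpha)\subset\varphi^{-1}(H_1')$, which gives \eqref{eq:funct}.

Finally, there is $\beta\in H$ such that $\alpha-\beta^{0,2}\in T(\alpha)^{0,2}$.
If $T(\alpha)^{2,0}=0$, then $\alpha=\beta^{0,2}$ is rational.
\end{proof}

\subsection{Elliptic surfaces}\label{s:ell}
Let $X$ be a compact K\"ahler surface.
Let $f:X\to C$ be an elliptic fibration, i.e., a holomorphic map onto a smooth compact curve whose general fibre is a connected curve of genus one.
Let $C^\circ\subset C$ be the set of regular values of $f$.
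For any space $Y$ over $C$, we denote by $Y^\circ$, $Y_O$ and $Y_t$ its restrictions to $C^\circ$, to an open set $O\subset C$, and to a point $t\in C$.
Forms and classes on $C$ are pulled back to $Y$ without change of notation.

Let $f_J:J\to C$ be the Jacobian fibration \cite[Sections V.9--V.11]{BHPV04}.
It is a smooth projective elliptic surface with a zero section, such that $J_t={\rm Pic}^0(X_t)$ for $t\in C^\circ$.
Let $e_J\in H^2(J,\Q)$ be the class of the zero section.

Let $O\subset C^\circ$ be a small disc.
A section of $X_O$ gives an identification $X_O\simeq J_O$, and two such identifications differ by a fibrewise translation.
In a flat fibre coordinate $z$, a holomorphic $2$-form on $J_O$ can be written $a(t)\,dt\wedge dz$, so it is invariant under these translations.
The holomorphic $2$-forms on $X^\circ$ and on $J^\circ$ are therefore in canonical bijection.
This bijection preserves the $L^2$-norm, and square integrable holomorphic $2$-forms extend across divisors.
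We obtain an isomorphism
\begin{align}\label{eq:forms}
\sigma\in H^{2,0}(X)\mapsto\sigma_J\in H^{2,0}(J).
\end{align}
The local expression also shows that the quotient of two nonzero elements of $H^{2,0}(J)$ is a meromorphic function on $C$.

Since $X$ is K\"ahler, the class of a fibre is not zero.
We fix $e\in H^2(X,\Q)$ such that $\int_{X_t}e=1$, and we represent it by
\begin{align}\label{eq:e}
\sigma+\omega+\ol\sigma,
\end{align}
where $\sigma$ is a holomorphic $2$-form, and $\omega$ is a closed real $(1,1)$-form.

\begin{defin}\label{def:T}
Put
\begin{align}
&\alpha=\ol{\sigma_J}\in H^{0,2}(J),&T=T(\alpha)\subset H^2(J,\Q).
\end{align}
\end{defin}

\begin{prop}\label{prop:proj}
The Hodge structure $T$ is isomorphic to a subquotient of $H^2(X,\Q)$.
If $T=0$, then $X$ is projective.
\end{prop}
\begin{proof}
See Section \ref{s:tr}.
\end{proof}

Here is the main result of the paper.

\begin{thm}\label{thm:main}
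Assume that $C$ has positive genus.
Let $a_0,\ldots,a_4\in\Q$ be such that $\sum_ia_i\pi_i$ is analytic on $X\times X$.
\begin{enumerate}[\indent 1)]
\item If $\dim T^{2,0}\ge2$, then $a_1=a_3$.
\item If the quotients of the nonzero elements of $T^{2,0}$ generate the field of meromorphic functions on $C$, then $a_1=a_2=a_3$.
\end{enumerate}
\end{thm}
\begin{proof}
The proof occupies Sections \ref{s:local}--\ref{s:end}.
\end{proof}

Note that the assumption in 2) implies the one in 1).

\section{A direct image and its support}\label{S:direct}
The goal of this section is to attach to a coherent sheaf on $X\times X$ a finite set of isotropic subvarieties of $J\times J$.

In Section \ref{s:MN}, we desingularize two fibre products of $X$ over $C$.

In Section \ref{s:tr}, we prove Proposition \ref{prop:proj}.

In Section \ref{s:local}, we define the transform of a coherent sheaf, and we describe it locally.

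In Section \ref{s:iso}, we show that its support is isotropic.

\subsection{Two fibre products}\label{s:MN}
Put $M^\circ=X^\circ\times_{C^\circ}X^\circ$, and denote its points by $(y',y)$.
Let $d:M^\circ\to J^\circ$ be the difference map,
\begin{align}
d(y',y)=\cO_{X_t}(y'-y)\in J_t.
\end{align}
It is a proper submersion, and $(d,y)$ identifies $M^\circ$ with $J^\circ\times_{C^\circ}X^\circ$.

The map $d$ is meromorphic near the singular fibres.
Indeed, over a small disc, $X$ acquires a section after a finite base change.
It then becomes bimeromorphic to the base change of $J$, on which subtraction is meromorphic.
Meromorphy descends along the finite base change.

So the closure of the graph of $d$ in $X\times X\times J$ is an irreducible analytic subset.
Let $M$ be a resolution of this closure.
It is a compact K\"ahler threefold over $C$, which extends $M^\circ$, and which comes with holomorphic maps
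\begin{align}
&y',y:M\to X,&d:M\to J.
\end{align}

Put $N^\circ=X^\circ\times_{C^\circ}M^\circ$, and denote its points by $(x,y',y)$.
Let $N$ be a resolution of the closure of $N^\circ$ in $X\times M$.
It is a compact K\"ahler fourfold, with projections
\begin{align}
&p:N\to X,&q:N\to M.
\end{align}
Let $\cL$ be the line bundle on $N$ associated with the closure of the divisor
\begin{align}\label{eq:L}
\{x=y'\}-\{x=y\}
\end{align}
of $N^\circ$.
Its restriction to the fibre of $q$ over $(y',y)\in M^\circ$ is $d(y',y)$.

\subsection{Proof of Proposition \ref{prop:proj}}\label{s:tr}
If $V$ is a compact K\"ahler manifold, let $H_\tr(V)$ be the smallest Hodge substructure of $H^2(V,\Q)$ whose complexification contains $H^{2,0}(V)$.
The image of $H_\tr(V)$ under a morphism of Hodge structures is the smallest substructure whose complexification contains the image of $H^{2,0}(V)$.

For every $s\in H^{2,0}(X)$, the local expression $a(t)\,dt\wedge dz$ gives
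\begin{align}
y'^*s-y^*s=d^*s_J.
\end{align}
Therefore, $(y'^*-y^*)H_\tr(X)=d^*H_\tr(J)$.
Since $d$ is a surjective map of compact K\"ahler manifolds, $d^*$ is injective.
We get a surjective morphism of Hodge structures
\begin{align}
\psi:H_\tr(X)\to H_\tr(J),
\end{align}
which is given by \eqref{eq:forms} on the $(2,0)$-components.
As $\alpha$ vanishes modulo $H_\tr(J)$, we have $T\subset H_\tr(J)$.
This proves the first statement.

Assume that $T=0$.
By \eqref{eq:funct}, $\alpha$ is rational in $H_\tr(J)$.
So there is $\gamma\in H_\tr(X)$ such that $(\psi\gamma)^{0,2}=\alpha$, that is, $\gamma^{0,2}=\ol\sigma$.
The orthogonal of the class $F$ of a fibre is a Hodge substructure whose complexification contains $H^{2,0}(X)$.
Hence $\gamma F=0$.
It follows that $e-\gamma$ is a rational $(1,1)$-class with $(e-\gamma)F=1$.
For large $m$, we have $(e-\gamma+mF)^2>0$.
A compact surface with a line bundle of positive self-intersection is projective \cite[Section IV.6]{BHPV04}, which finishes the proof.
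\qed

\subsection{The transform of a coherent sheaf}\label{s:local}
Let $\cF$ be a coherent sheaf on $X\times X$.

\begin{defin}
Put
\begin{align}\label{eq:hat}
\widehat\cF=R(q\times q)_*\left(L(p\times p)^*\cF\otimes(\cL\boxtimes\cL)\right).
\end{align}
\end{defin}

By Grauert's theorem, $\widehat\cF$ is an object of $\Db(M\times M)$.
Set
\begin{align}
\delta=d\times d:M\times M\to J\times J.
\end{align}

Let $O\subset C^\circ$ be a small disc, and identify $X_O$ with $J_O$ by means of a section.
With $u=d(y',y)=y'-y$, the points of $M_O$ and $N_O$ can be written $(u,y)$ and $(x,u,y)$.
Let $\cP$ be the line bundle on $J_O\times_OJ_O$ associated with the divisor
\begin{align}\label{eq:P}
\{x=u\}-\{x=0\}.
\end{align}
We write $\cP(x,u)$, $\cP(y,u)$, etc.\ for its various inverse images.
By \eqref{eq:L}, $\cL=\cP(x-y,u)$ on $N_O$.
For fixed $u$, the line bundle $\cP$ has degree zero.
So $\cP(x-y,u)\otimes\cP(x,u)^{-1}\otimes\cP(y,u)$ is trivial on each fibre of $(x,u,y)\mapsto u$.
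By the see-saw principle, there is a line bundle $\cQ$ on $J_O$ such that
\begin{align}\label{eq:square}
\cL\simeq\cP(x,u)\otimes\cP(y,u)^{-1}\otimes\cQ(u).
\end{align}

Let $O_1,O_2$ be two such discs.
We use the indices $1,2$ for the two factors of a product, and we put $\cP_i=\cP(y_i,u_i)$.

\begin{prop}\label{prop:local}
For $k\in\mathbf Z$, there is a coherent sheaf $\cK^k$ on $J_{O_1}\times J_{O_2}$ such that on $M_{O_1}\times M_{O_2}$,
\begin{align}\label{eq:local}
\cH^k\widehat\cF\simeq\cP_1^{-1}\otimes\cP_2^{-1}\otimes\delta^*\cK^k.
\end{align}
\end{prop}
\begin{proof}
Over $O_1\times O_2$, the maps $p\times p$ and $\delta$ are submersions, and so they are flat.
Moreover, $q\times q$ is the base change along $\delta$ of the proper map
\begin{align}\label{eq:pr}
(x_1,u_1,x_2,u_2)\mapsto(u_1,u_2).
\end{align}
Let $\cK^k$ be the $k$-th direct image under \eqref{eq:pr} of
\begin{align}
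\cF(x_1,x_2)\otimes\cP(x_1,u_1)\otimes\cP(x_2,u_2)\otimes\cQ(u_1)\otimes\cQ(u_2).
\end{align}
It is coherent by Grauert's theorem.
Now \eqref{eq:local} follows from \eqref{eq:square}, from the projection formula, and from flat base change \cite[Chapter III]{BS76}.
\end{proof}

\subsection{Isotropy of the support}\label{s:iso}
Let $Z\subset J\times J$ be an irreducible subvariety.
Let $\wt Z$ be a resolution of $Z$, and let $j_1,j_2:\wt Z\to J$ be the two projections.

\begin{defin}
The subvariety $Z$ is called \emph{isotropic} if for every $s\in T^{2,0}$,
\begin{align}\label{eq:isot}
j_1^*s+j_2^*s=0.
\end{align}
\end{defin}

\begin{thm}\label{thm:iso}
Let $W$ be an irreducible component of ${\rm Supp}\,\widehat\cF$ which meets $M^\circ\times M^\circ$, and put $Z=\delta(W)$.
Then $W=\delta^{-1}(Z)$ over $C^\circ\times C^\circ$, and $Z$ is isotropic.
\end{thm}
\begin{proof}
There is $k\in\mathbf Z$ such that $W$ is a component of the support of $\cH=\cH^k\widehat\cF$.
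Over $C^\circ\times C^\circ$, the map $\delta$ is a proper submersion with connected fibres.
By \eqref{eq:local}, the support of $\cH$ is there the inverse image of an analytic subset, and so is each of its components.
This gives the first statement.
By the theorems of Remmert and Chow, $Z$ is a projective variety.

\underline{Step 1: a line bundle.}
Let $Z'$ be the regular part of $Z\cap(J^\circ\times J^\circ)$, which we also view as an open subset of $\wt Z$.
Let $\wt W$ be a resolution of the closure of $\delta^{-1}(Z')$ in $\wt Z\times M\times M$.
It is a compact K\"ahler manifold, with holomorphic maps
\begin{align}
&\varpi:\wt W\to\wt Z,&w:\wt W\to M\times M.
\end{align}
Over $Z'$, the map $\varpi$ is just $\delta$.
Its fibres are products of two fibres of $f$, with coordinates $(y_1,y_2)$.
The maps $y_1,y_2:\wt W\to X$ are holomorphic on the whole of $\wt W$.

Since $w(\wt W)=W$ lies in the support of $\cH$, the generic rank $r$ of $w^*\cH$ is positive.
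Let $\cN$ be the bidual of $\Lambda^r(w^*\cH)$.
It is a holomorphic line bundle on $\wt W$.
Choose a small nonempty open set $U\subset Z'$, lying over some $O_1\times O_2$, on which the restriction of $\cK^k$ is free.
By \eqref{eq:local}, on $\varpi^{-1}(U)$,
\begin{align}\label{eq:N}
\cN\simeq\cP_1^{-r}\otimes\cP_2^{-r}.
\end{align}

\underline{Step 2: a rational class.}
Put
\begin{align}
\kappa=\varpi_*\left[c_1(\cN)\,y_1^*e\,y_2^*e\right]\in H^2(\wt Z,\Q).
\end{align}
We claim that
\begin{align}\label{eq:kappa}
\kappa^{2,0}=-r\left(j_1^*\sigma_J+j_2^*\sigma_J\right).
\end{align}
Let $h$ be a Hermitian metric on $\cN$.
By \eqref{eq:e}, $\kappa^{2,0}$ is represented by the current
\begin{align}\label{eq:current}
\varpi_*\left[c_1(\cN,h)\wedge\left(y_1^*\sigma\wedge y_2^*\omega+y_1^*\omega\wedge y_2^*\sigma\right)\right].
\end{align}
This current is closed and of type $(2,0)$, so it is a holomorphic $2$-form.
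It is therefore enough to prove \eqref{eq:kappa} on $U$, where $\varpi_*$ is an ordinary integral along the fibre.

Replace $h$ by another metric over $\varpi^{-1}(U)$.
The form in brackets in \eqref{eq:current} changes by $\ol\partial$ of a form of type $(4,1)$.
The integral of a $(4,1)$-form along two-dimensional fibres vanishes, so \eqref{eq:current} is unchanged on $U$.
By \eqref{eq:N}, we can thus replace $c_1(\cN,h)$ by $-r\left(c_1(\cP_1)+c_1(\cP_2)\right)$, where the Chern forms come from metrics on $\cP$.

Let $\int_y$ be the integral along the fibre of $(y,u)\in J_O\times_OJ_O\mapsto u\in J_O$.
We have
\begin{align}\label{eq:three}
&\int_y y^*\omega=1,&&\int_y y^*\sigma=0,&&\int_yc_1(\cP)\wedge y^*\sigma=\sigma_J.
\end{align}
The first two identities are clear.
In the third one, by the Poincar\'e--Lelong formula and the same argument on types, we can replace $c_1(\cP)$ by the current $[y=u]-[y=0]$.
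The divisor $\{y=u\}$ contributes $\sigma_J$.
The divisor $\{y=0\}$ contributes nothing, because a holomorphic $2$-form vanishes on the zero section.

By \eqref{eq:three} and Fubini's theorem, on $U$,
\begin{align}
\begin{aligned}
\varpi_*\left[c_1(\cP_1)\wedge y_1^*\sigma\wedge y_2^*\omega\right]&=j_1^*\sigma_J,\\
\varpi_*\left[c_1(\cP_2)\wedge y_1^*\sigma\wedge y_2^*\omega\right]&=0.
\end{aligned}
\end{align}
The same identities hold with the indices $1,2$ exchanged.
This proves \eqref{eq:kappa}.

\underline{Step 3: conclusion.}
Since $J$ and $\wt Z$ are projective,
\begin{align}
\varphi=j_1^*+j_2^*:H^2(J,\Q)\to H^2(\wt Z,\Q)
\end{align}
is a morphism of polarizable Hodge structures.
By \eqref{eq:kappa}, $\varphi\alpha$ is the $(0,2)$-component of the rational class $-\kappa/r$.
By \eqref{eq:funct}, $\varphi(T)=T(\varphi\alpha)=0$.
This implies \eqref{eq:isot}, and the theorem follows.
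\end{proof}

\section{Proof of the main result}\label{S:proof}
In this section, we convert Theorem \ref{thm:iso} into linear relations satisfied by all the analytic classes on $X\times X$.

In Section \ref{s:surf}, we establish numerical identities for isotropic surfaces.

In Section \ref{s:chhat}, we express the Chern character of $\widehat\cF$ in terms of these surfaces.

In Section \ref{s:end}, we apply the Riemann--Roch--Grothendieck formula, and we complete the proof of Theorem \ref{thm:main}.

In Section \ref{s:A}, we deduce Theorem \ref{thm:A}.

In Sections \ref{s:surf}--\ref{s:end}, we assume that $C$ has positive genus, and that $\dim T^{2,0}\ge2$.
We fix a nonzero holomorphic $1$-form $\eta$ on $C$, and a nonzero element $s\in T^{2,0}$.
Put
\begin{align}
&I=\int_C\eta\wedge\ol\eta\neq0,&I'=\int_Js\wedge\ol s\neq0.
\end{align}

\subsection{Isotropic surfaces}\label{s:surf}
Let $Z\subset J\times J$ be an irreducible subvariety, and put $k_i=f_J\circ j_i:\wt Z\to C$.
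If $\dim Z=2$, set
\begin{align}\label{eq:lambda}
\begin{aligned}
\lambda_i(Z)&=\int_{\wt Z}k_1^*\eta\;k_2^*\ol\eta\;j_i^*e_J,\qquad i=1,2,\\
\lambda_3(Z)&=\int_{\wt Z}j_1^*s\;j_2^*\ol s.
\end{aligned}
\end{align}

\begin{prop}\label{prop:surf}
If $Z$ is isotropic, then $\dim Z\le2$.
If moreover $\dim Z=2$, then
\begin{align}\label{eq:rel1}
\lambda_1(Z)=\lambda_2(Z),
\end{align}
and under the assumption of Theorem \ref{thm:main} 2),
\begin{align}\label{eq:rel2}
I\lambda_3(Z)=-I'\lambda_1(Z).
\end{align}
\end{prop}
\begin{proof}
The form $j_i^*s$ vanishes if and only if $j_i$ is not surjective.
By \eqref{eq:isot}, either both $j_1,j_2$ are surjective, or neither is.

In the second case, $Z$ is contained in a product of two curves, and it is equal to this product if $\dim Z=2$.
The integrands of $\lambda_1,\lambda_2$ contain a class of degree $3$ coming from one of the curves, and $j_1^*s=0$.
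So the three numbers \eqref{eq:lambda} vanish.

Assume now that $j_1,j_2$ are surjective.
At a general point of $Z$, the form $\mathrm{pr}_1^*s+\mathrm{pr}_2^*s$ on $J\times J$ is nondegenerate.
Since it vanishes on $Z$, we get $\dim Z=2$.
By \eqref{eq:isot}, $j_1^*(s\wedge\ol s)=j_2^*(s\wedge\ol s)$.
Integrating over $\wt Z$ gives
\begin{align}\label{eq:deg}
\deg j_1=\deg j_2.
\end{align}

Take $s'\in T^{2,0}$ not proportional to $s$.
Then $h=s'/s$ is a nonconstant meromorphic function on $C$.
Applying \eqref{eq:isot} to $s$ and to $s'$, we get
\begin{align}\label{eq:h}
h\circ k_1=h\circ k_2.
\end{align}
Hence the image of $(k_1,k_2):\wt Z\to C\times C$ is a curve.
Let $\Gamma$ be its normalization, so that $(k_1,k_2)$ factors through $\wt Z\to\Gamma$.
We still denote by $k_i:\Gamma\to C$ the induced maps, and by $m_i>0$ their degrees.
By \eqref{eq:h}, $m_1\deg h=m_2\deg h$, so that $m_1=m_2$.

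Let $\varepsilon_i$ be the degree of $j_i^*e_J$ on a general fibre of $\wt Z\to\Gamma$.
The product of $e_J$ with the class of a fibre of $f_J$ is the class of a point.
Pulling this identity back by $j_i$, we find
\begin{align}\label{eq:eps}
\deg j_i=m_i\varepsilon_i.
\end{align}
By \eqref{eq:deg} and \eqref{eq:eps}, $\varepsilon_1=\varepsilon_2$.
On the other hand, by integration along the fibres of $\wt Z\to\Gamma$,
\begin{align}\label{eq:lam}
\lambda_i(Z)=\varepsilon_i\int_\Gamma k_1^*\eta\wedge k_2^*\ol\eta,\qquad i=1,2.
\end{align}
This proves \eqref{eq:rel1}.

Under the assumption of Theorem \ref{thm:main} 2), equation \eqref{eq:h} holds for every meromorphic function $h$ on $C$.
Thus $k_1=k_2$, the curve $\Gamma$ is the diagonal, and $m_1=1$.
By \eqref{eq:eps} and \eqref{eq:lam}, $\lambda_1(Z)=I\deg j_1$.
By \eqref{eq:isot}, $\lambda_3(Z)=-I'\deg j_1$.
This gives \eqref{eq:rel2}, and ends the proof.
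\end{proof}

\subsection{The Chern character of the transform}\label{s:chhat}
Consider the following classes on $M$,
\begin{align}\label{eq:b}
&\beta_0=y^*e,&&\beta_1=d^*e_J\;y^*e,&&\beta=d^*s\;y^*e.
\end{align}
We define three classes of degree $8$ on $M\times M$ by
\begin{align}
&\Omega_1=\eta\beta_1\boxtimes\ol\eta\beta_0,&&\Omega_2=\eta\beta_0\boxtimes\ol\eta\beta_1,&&\Omega_3=\beta\boxtimes\ol\beta.
\end{align}

\begin{prop}\label{prop:cycle}
If $\cF$ is a coherent sheaf on $X\times X$, there are finitely many isotropic surfaces $Z_l\subset J\times J$ and rational numbers $n_l$ such that for $i=1,2,3$,
\begin{align}\label{eq:cycle}
\int_{M\times M}\ch(\widehat\cF)\,\Omega_i=\sum_ln_l\lambda_i(Z_l).
\end{align}
\end{prop}
\begin{proof}
Since $\dim M\times M=6$, only $\ch_2(\widehat\cF)$ contributes to the integral.
Put $V^\circ=M^\circ\times M^\circ$, and $S=V^\circ\cap{\rm Supp}\,\widehat\cF$.
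By Theorem \ref{thm:iso} and Proposition \ref{prop:surf}, $S$ has codimension at least $2$ in $V^\circ$.
Let $W_l$ be the closures of its components of codimension $2$.
Then the $Z_l=\delta(W_l)$ are isotropic surfaces.

By \eqref{eq:supp}, the restriction of $\ch_2(\widehat\cF)$ to $V^\circ$ comes from $H^4_S(V^\circ,\Q)$.
This group is spanned by the fundamental classes of the components of $S$ of codimension $2$.
So there are $n_l\in\Q$ such that
\begin{align}\label{eq:diff}
\ch_2(\widehat\cF)-\sum_ln_l[W_l]
\end{align}
vanishes on $V^\circ$.
The Poincar\'e dual of \eqref{eq:diff} then comes from $H_8(B,\Q)$, where $B$ is the complement of $V^\circ$ in $M\times M$.

We claim that the $\Omega_i$ restrict to zero on $B$.
Put $M^\infty=M\setminus M^\circ$.
It lies over a finite subset of $C$, so $\eta,\ol\eta$ vanish in $H^1(M^\infty,\C)$.
Its image under $d$ is a curve in $J$, and the integral of $s$ on each component of this curve is zero.
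So $d^*s,d^*\ol s$ vanish in $H^2(M^\infty,\C)$.
Each $\Omega_i$ is thus the external product of two classes coming from $H^\bullet(M,M^\infty;\C)$.
Since $B=(M^\infty\times M)\cup(M\times M^\infty)$, it comes from $H^\bullet(M\times M,B;\C)$, which is our claim.

Consequently, \eqref{eq:diff} pairs trivially with $\Omega_i$.
Finally, $y_1^*e\,y_2^*e$ has degree one on the general fibre of $W_l\to Z_l$.
By \eqref{eq:lambda} and \eqref{eq:b}, $\int_{W_l}\Omega_i=\lambda_i(Z_l)$, and \eqref{eq:cycle} follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}\label{s:end}
Put
\begin{align}
\rho=\exp\left(c_1(\cL)\right)\,\Td(TN)\,q^*\Td(TM)^{-1}\in H^{\rm even}(N,\Q).
\end{align}
For $b\in H^\bullet(M,\C)$, set
\begin{align}
R(b)=p_*\left(\rho\,q^*b\right)\in H^\bullet(X,\C).
\end{align}
The map $R$ is $H^\bullet(C,\C)$-linear, it preserves the parity, and it commutes with complex conjugation.
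By \eqref{eq:rrg}, \eqref{eq:hat}, and the projection formula, for $b,b'\in H^\bullet(M,\C)$,
\begin{align}\label{eq:adj}
\int_{M\times M}\ch(\widehat\cF)\,(b\boxtimes b')=\int_{X\times X}\ch(\cF)\left(R(b)\boxtimes R(b')\right).
\end{align}

Put $\nu_0=R(\beta_0)$, $\nu_1=R(\beta_1)$, and $\nu=R(\beta)$.
For $c\in H^\bullet(X\times X,\C)$, set
\begin{align}\label{eq:Lambda}
\begin{aligned}
\Lambda_1(c)&=\int_{X\times X}c\,\left(\eta\nu_1\boxtimes\ol\eta\nu_0\right),\\
\Lambda_2(c)&=\int_{X\times X}c\,\left(\eta\nu_0\boxtimes\ol\eta\nu_1\right),\\
\Lambda_3(c)&=\int_{X\times X}c\,\left(\nu\boxtimes\ol\nu\right).
\end{aligned}
\end{align}
By \eqref{eq:cycle} and \eqref{eq:adj}, $\Lambda_i(\ch(\cF))=\sum_ln_l\lambda_i(Z_l)$.
By Proposition \ref{prop:an}, every analytic class is a linear combination of total Chern characters.
So Proposition \ref{prop:surf} shows that for every analytic class $c$,
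\begin{align}\label{eq:R1}
\Lambda_1(c)=\Lambda_2(c),
\end{align}
and, under the assumption of 2),
\begin{align}\label{eq:R2}
I\Lambda_3(c)=-I'\Lambda_1(c).
\end{align}

To evaluate the $\Lambda_i$ on the K\"unneth components, we only need the restrictions of $\nu_0,\nu_1,\nu$ to a smooth fibre.

\begin{prop}\label{prop:fibre}
If $t\in C^\circ$, then in $H^\bullet(X_t,\C)$,
\begin{align}\label{eq:fibre}
&\nu_{0|X_t}=1-[{\rm pt}],&&\nu_{1|X_t}=1,&&\nu_{|X_t}=0.
\end{align}
\end{prop}
\begin{proof}
Since $N$ and $X$ are smooth over $C^\circ$, the map $p_*$ commutes with the restriction to the fibres over $t$.
Identify $X_t$ with $E=J_t$.
Then $N_t=E^3$, with coordinates $(x,u,y)$, and $p$ is the projection onto $x$.
The bundles $TN$ and $TM$ are topologically trivial on $N_t$ and $M_t$.
So $\rho$ restricts to $\exp(c_1(\cL))$.

The classes $y^*e$, $d^*e_J$ and $d^*s$ restrict to $[y=0]$, $[u=0]$ and $0$.
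In particular, $\nu_{|X_t}=0$.
On $\{y=0\}=E\times E$, by \eqref{eq:L}, the class $c_1(\cL)$ becomes
\begin{align}
\ell=[x=u]-[x=0].
\end{align}
Therefore, $\nu_{0|X_t}$ and $\nu_{1|X_t}$ are the integrals in the variable $u$ of $\exp(\ell)$ and of $\exp(\ell)[u=0]$.
The class $\ell$ has degree $0$ on $\{u=0\}$, it has degree $1$ on $\{x=0\}$, and $\ell^2=-2$.
These three facts give the first two identities in \eqref{eq:fibre}.
\end{proof}

Let $c=\sum_ia_i\pi_i$.
For $\gamma\in H^2(X,\C)$, we have $\int_X\eta\,\ol\eta\,\gamma=I\int_{X_t}\gamma$.
By \eqref{eq:pair}, \eqref{eq:Lambda} and \eqref{eq:fibre},
\begin{align}\label{eq:values}
\begin{aligned}
\Lambda_1(c)&=I\left(a_1\,\nu_1^{(0)}\int_{X_t}\nu_0^{(2)}+a_3\,\nu_0^{(0)}\int_{X_t}\nu_1^{(2)}\right)=-a_1I,\\
\Lambda_2(c)&=I\left(a_1\,\nu_0^{(0)}\int_{X_t}\nu_1^{(2)}+a_3\,\nu_1^{(0)}\int_{X_t}\nu_0^{(2)}\right)=-a_3I.
\end{aligned}
\end{align}
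If $c$ is analytic, \eqref{eq:R1} and \eqref{eq:values} give $a_1=a_3$.
This proves 1).

The class $\nu$ is even, and $\nu^{(0)}=0$.
Hence
\begin{align}
&\Lambda_3(c)=a_2I'',&I''=\int_X\nu^{(2)}\ol\nu^{(2)}.
\end{align}
Under the assumption of 2), if $c$ is analytic, \eqref{eq:R2} and \eqref{eq:values} give $a_2I''=a_1I'$.
The diagonal is analytic, and all its coefficients $a_i$ are equal to $1$.
So $I''=I'\neq0$, and $a_2=a_1$.
This proves 2).
\qed

\subsection{Proof of Theorem \ref{thm:A}}\label{s:A}
If $X$ is projective, the K\"unneth conjecture holds by \cite{Kle68,Mur90}.

Assume that $X$ is not projective.
By Kodaira's embedding theorem, $h^{2,0}(X)\ge1$.
Applying our assumption to $H^2(X,\Q)$ itself, we get $h^{2,0}(X)\ge2$.
The quotient of two independent holomorphic $2$-forms is a nonconstant meromorphic function.
So $X$ has algebraic dimension one, and there is an elliptic fibration $f:X\to C$ \cite[Section VI.5]{BHPV04}.

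We claim that $C$ has positive genus.
Since $b_1(X)>0$, there is a nonzero holomorphic $1$-form $\theta$ on $X$.
It is closed, so $\int_{X_t}i\theta\wedge\ol\theta$ does not depend on $t\in C^\circ$.
If this constant is zero, then $\theta=f^*\phi$ on $X^\circ$, where $\phi$ is a holomorphic $1$-form on $C^\circ$.
Otherwise, $\theta$ vanishes nowhere on the smooth fibres, and a nonzero holomorphic $2$-form on $X$ can be written $f^*\phi\wedge\theta$ on $X^\circ$.
In both cases, $\phi$ is nonzero, and it is square integrable by Fubini's theorem.
It therefore extends holomorphically to $C$, which proves the claim.

By Propositions \ref{prop:T} and \ref{prop:proj}, $T$ is a subquotient of $H^2(X,\Q)$ with $T^{2,0}\neq0$.
By our assumption, $\dim T^{2,0}\ge2$.
By Theorem \ref{thm:main} 1), neither $\pi_1$ nor $\pi_3$ is analytic.
\qed

\section{Examples}\label{S:examples}
In this last section, we construct surfaces to which Theorems \ref{thm:A} and \ref{thm:main} apply, and we prove Theorem \ref{thm:B}.

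In Section \ref{s:bundle}, we study principal elliptic bundles over a curve.

In Section \ref{s:kummer}, we obtain a simply connected example by a Kummer construction.

\subsection{Principal elliptic bundles}\label{s:bundle}
Let $C$ be a curve of genus at least two, and let $E$ be an elliptic curve with flat coordinate $z$.
Let $\xi$ be the conjugate of a holomorphic $1$-form on $C$.
We denote by $X_\xi$ the smooth manifold $C\times E$, equipped with the complex structure whose $(1,0)$-forms are generated by those of $C$ and by
\begin{align}
\vartheta=dz+\xi.
\end{align}
Locally on $C$, we have $\xi=d\ol g$ with $g$ holomorphic, and $z+\ol g$ is a holomorphic fibre coordinate.
So $X_\xi\to C$ is a holomorphic principal $E$-bundle.
The $X_\xi$ form a holomorphic family of deformations of $X_0=C\times E$.
If $\omega_C$ is a K\"ahler form on $C$, then $\omega_C+i\vartheta\wedge\ol\vartheta$ is a K\"ahler form on $X_\xi$.

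The Jacobian of $X_\xi$ is $J=C\times E$.
We take for $e$ the class of $\mu\,dz\wedge d\ol z$, where the constant $\mu$ is chosen so that the integral on $E$ is $1$.
Since $dz=\vartheta-\xi$, the $(2,0)$-component of this form is $\mu\,\ol\xi\wedge\vartheta$.
Therefore,
\begin{align}\label{eq:alpha}
\alpha=\ol\mu\,\xi\wedge d\ol z.
\end{align}
The map $\xi\mapsto\alpha$ is a linear isomorphism from $H^{0,1}(C)$ onto $H^{0,2}(J)$.

\begin{prop}\label{prop:ex}
The following statements hold.
\begin{enumerate}[\indent a)]
\item For $\xi$ outside a countable union of proper affine subspaces of $H^{0,1}(C)$, we have $T^{2,0}=H^{2,0}(J)$.
\item Assume that the Jacobian variety of $C$ has no elliptic isogeny factor, and that $E$ has no complex multiplication.
Then every $X_\xi$ satisfies the assumptions of Theorem \ref{thm:A}.
For all but countably many $\xi$, the K\"unneth conjecture fails for $X_\xi$.
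\end{enumerate}
\end{prop}
\begin{proof}
By definition, $\alpha\in\gamma^{0,2}+T^{0,2}$ for some $\gamma\in H^2(J,\Q)$.
There are only countably many pairs formed by a rational class and a Hodge substructure.
Together with \eqref{eq:alpha}, this gives a).

Under the assumptions of b), the Hodge group of ${\rm Jac}(C)\times E$ is the product of the Hodge group of ${\rm Jac}(C)$ by ${\rm SL}_2$ \cite[Proposition 3.8]{MZ99}.
So the Hodge substructures of $H^1(C,\Q)\otimes H^1(E,\Q)$ are of the form $H\otimes H^1(E,\Q)$, where $H$ is a substructure of $H^1(C,\Q)$.
If $H\neq0$, then $\dim H\ge4$, and $H\otimes H^1(E,\Q)$ has $h^{2,0}\ge2$.

The Leray filtration of $H^2(X_\xi,\Q)$ is a filtration by Hodge substructures.
Its graded pieces are $\Q(-1)$, $H^1(C,\Q)\otimes H^1(E,\Q)$, and $\Q(-1)$.
Hence no simple subquotient of $H^2(X_\xi,\Q)$ has $h^{2,0}=1$, and the same is then true for all subquotients.

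Finally, $\alpha$ is rational for countably many $\xi$ only.
For the other $\xi$, Propositions \ref{prop:T} and \ref{prop:proj} show that $\dim T^{2,0}\ge2$, and Theorem \ref{thm:main} 1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} a)]
Take a non-hyperelliptic curve $C$, and take $\xi$ as in Proposition \ref{prop:ex} a).
Then $T^{2,0}=H^{1,0}(C)\wedge dz$.
Since the canonical map of $C$ is an embedding, the assumption of Theorem \ref{thm:main} 2) holds.
So $\sum_ia_i\pi_i$ can only be analytic if $a_1=a_2=a_3$.
The converse was observed at the end of Section \ref{s:ch}.
The parameter $\xi$ can be taken arbitrarily close to $0$, and the K\"unneth conjecture holds for $X_0=C\times E$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B} b)}\label{s:kummer}
Take for $C$ a curve of genus two, with hyperelliptic involution $\iota$.
Take $\xi$ as in Proposition \ref{prop:ex} a), and put $X=X_\xi$.
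Then $\dim T^{2,0}=2$.

Put $V=X\times E$.
On the underlying smooth manifold $C\times E\times E$, set
\begin{align}
\tau=(\iota,-1,-1).
\end{align}
Since $\iota^*\xi=-\xi$, we have $\tau^*\vartheta=-\vartheta$, so that $\tau$ is a holomorphic involution of $V$.
It acts by $(-1)^i$ on $H^i(V,\Q)$, and it has $96$ fixed points, all isolated.
Let $\phi:\wt V\to V$ be the blow-up of these points, and let
\begin{align}
\chi:\wt V\to K=\wt V/\tau
\end{align}
be the quotient map.
Then $K$ is a smooth compact threefold.
It is a finite image of a K\"ahler manifold, so it is K\"ahler \cite{Var84}.

\underline{Step 1: the threefold $K$ is simply connected.}
For $i=1,2,3$, let $G_i$ be the group formed by all the lifts, to the universal cover of the $i$-th factor of $C\times E\times E$, of the identity and of the involution of this factor.
We call these lifts even and odd respectively.
The quotient of each factor by its involution is a sphere.
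So $G_i$ is generated by odd elements of order two which have a fixed point.

The space $V/\tau$ is the quotient of the universal cover of $V$ by the group $G\subset G_1\times G_2\times G_3$ of triples of elements with the same parity.
Let $G'\subset G$ be the subgroup generated by the elements which have a fixed point.
It contains every triple $(g_1,g_2,g_3)$ of generators as above.
It therefore contains
\begin{align}
(g_1,g_2,g_3)(g_1',g_2,g_3)=(g_1g_1',1,1),
\end{align}
as well as the analogous elements for the other two factors.
These elements generate the even part of $G$, so $G'=G$.
By Armstrong's theorem \cite{Arm68}, the fundamental group of $V/\tau$ is $G/G'$, which is trivial.
The map $K\to V/\tau$ replaces contractible neighbourhoods of the singular points by tubular neighbourhoods of copies of $\mathbf P^2$.
By van Kampen's theorem, $K$ is simply connected.

\underline{Step 2: the K\"unneth conjecture fails for $K$.}
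We indicate by a superscript the manifold to which a K\"unneth component belongs.
We have $\chi^*\chi_*=1+\tau^*$ and $\phi_*\phi^*=1$.
Since $\tau^*=1$ on $H^2(V,\Q)$, we get an identity of correspondences,
\begin{align}
\phi_*\chi^*\circ\pi_2^K\circ\chi_*\phi^*=2\pi_2^V.
\end{align}
Assume that $\pi_2^K$ is analytic.
By Proposition \ref{prop:an}, so is
\begin{align}\label{eq:pV}
\pi_2^V=\pi_2^X\boxtimes\pi_0^E+\pi_1^X\boxtimes\pi_1^E+\pi_0^X\boxtimes\pi_2^E.
\end{align}
Restrict \eqref{eq:pV} to $X\times X\times\Delta_E$, and push it forward to $X\times X$.
The integral of $\pi_j^E$ on $\Delta_E$ is $(-1)^jb_j(E)$.
We find that
\begin{align}
\pi_2^X-2\pi_1^X+\pi_0^X
\end{align}
is analytic.
This contradicts Theorem \ref{thm:main} 1).

The construction of $K$ can be performed in families over $H^{0,1}(C)$, and $\xi$ can be taken arbitrarily small.
For $\xi=0$, the threefold $K$ is a finite quotient of a product of curves blown up at finitely many points.
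It is then projective, and its K\"unneth components are algebraic, because this property is stable under products, blow-ups of points and finite quotients.
Theorem \ref{thm:B} is proved.
\qed

\begin{re}
Let $Y$ be one of the above examples.
The projector $\pi_i^Y$ is the composition of the inverse image to $Y\times\mathbf P^m$, of $\pi_i^{Y\times\mathbf P^m}$, and of the restriction to $Y\times\{{\rm pt}\}$.
So the K\"unneth conjecture fails for $Y\times\mathbf P^m$.
It therefore holds for all compact K\"ahler manifolds of dimension $n$ if and only if $n\le1$, and for all the simply connected ones if and only if $n\le2$.
\end{re}

\end{document}
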